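\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\trace}{\operatorname{trace}}
\newcommand{\dG}{\widehat{G}}
\newcommand{\dT}{\widehat{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fj}{\mathfrak{j}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

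\title{Arthur packets for $p$-adic groups and double Springer fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a split $p$-adic group with connected centre, of any type, and let $\psi$ be an unramified Arthur parameter. We show that the Jacquet modules of the ABV-packet of $\psi$, with their endoscopic pairing, are computed by an explicit projective variety of Borel subgroups of the dual group. A character occurs in these Jacquet modules exactly when the corresponding part of the variety is non-empty. The key step is a proof that Arthur's sign $\langle s_\psi,\pi\rangle$ agrees with Vogan's geometric sign for all Iwahori-spherical members of the packet. It uses the noncommutative Springer resolution of Bezrukavnikov and Mirkovi\'c.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In 1993 Vogan proposed that the Arthur packets of a $p$-adic group are cut out by microlocal stalks of perverse sheaves on a space of Langlands parameters \cite{Vogan}. Cunningham and Ray proved this for $\GL_n$ \cite{CR}. It is now known for classical groups, subject to a twisted Kazhdan--Lusztig hypothesis, and Vogan's ABV-packets have been put forward as the definition of Arthur packets in general \cite{CHLLRX}. What remains is to understand the packets so defined, since microlocal stalks are hard to compute.

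For tempered parameters there is a model answer. By Kazhdan and Lusztig \cite{KL}, the Iwahori-spherical part of a tempered L-packet is the homology of the variety of Borel subgroups containing the Frobenius and the monodromy. In this paper we prove the analogue for Arthur packets, at the level of Jacquet modules, uniformly in all types.

Let $G$ be split over a $p$-adic field $F$, with connected centre, and let
\[
\psi: W_F\times \SL_2(\CC)\times\SL_2(\CC)\to \dG
\]
be an unramified Arthur parameter. Write $B_+$ and $B_-$ for the upper and lower triangular subgroups of $\SL_2(\CC)$. The \emph{double Springer fibre} of $\psi$ is the projective variety
\[
\cB_\psi \coloneqq \{\text{Borel subgroups } B\subset \dG \mid \psi(W_F\times B_+\times B_-)\subset B\}.
\]
The infinitesimal parameter of $\psi$ takes values in each $B\in\cB_\psi$. So $B$ determines an element $t$ of the dual torus $\dT$, that is, an unramified character $\nu_t$ of $T(F)$. This divides $\cB_\psi$ into open and closed pieces $\cB_\psi(t)$.

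Let $\Pi^I_\psi$ be the set of Iwahori-spherical members of the ABV-packet of $\psi$. Let $\langle s,\pi\rangle$ be the pairing with $Z_{\dG}(\psi)$, and let $r(\pi)$ be the normalized Jacquet module of $\pi$ along a Borel subgroup. Our main result, Theorem~\ref{thm:main}, says that
\begin{equation}\label{eq:main}
\sum_{\pi\in\Pi^I_\psi}\langle 1,\pi\rangle\,[r(\pi):\nu_t] \;=\; \chi\big(\cB_\psi(t)\big),
\end{equation}
where $\chi$ is the Euler characteristic, and gives a signed version of this formula for each $\langle s,\pi\rangle$. It also says that no accidental vanishing occurs:
\begin{equation}\label{eq:iff}
\nu_t \text{ occurs in } r(\pi) \text{ for some }\pi\in\Pi^I_\psi
\quad\Longleftrightarrow\quad \cB_\psi(t)\neq\emptyset .
\end{equation}
The right-hand sides involve no perverse sheaves and no Kazhdan--Lusztig polynomials. As an application, Corollary~\ref{cor:parahoric} computes the dimension of the vectors in the packet fixed by any parahoric subgroup of $G(\cO_F)$, and decides when it is zero.

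Along the way we settle, for $\Pi^I_\psi$, a question of signs. Put $s_\psi=\psi(1,1,-1)$. The coefficient of $\pi$ in Arthur's stable distribution is $\langle s_\psi,\pi\rangle$. In Vogan's it is $(-1)^{d(\pi)-d(\psi)}\langle 1,\pi\rangle$, where $d(\pi)$ and $d(\psi)$ are the dimensions of the orbits attached to $\pi$ and $\psi$. The two must agree if ABV-packets are to have the positivity required by \cite[Conjecture 6.1]{Arthur}; see also \cite[Conjecture 1]{CFMMX}. Theorem~\ref{thm:sign} shows that they do:
\begin{equation}\label{eq:sign}
\langle s_\psi,\pi\rangle=(-1)^{d(\pi)-d(\psi)}\langle 1,\pi\rangle,\qquad \forall \pi\in\Pi^I_\psi .
\end{equation}

Here is an outline of the proof. To each $t$ we attach a smooth variety $X(t)$ with a $\CC^\times$-action and a function $\xi$ of weight $2$. Put $H^n(t)=H^n(X(t),\xi^{-1}(1))$. We prove three equalities:
\begin{align*}
\sum_{\pi}\langle 1,\pi\rangle[r(\pi):\nu_t]
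&=\sum_n\dim H^n(t) &&\text{(Proposition~\ref{prop:model})}\\
&=\sum_n(-1)^n\trace\big(s_\psi, H^n(t)\big) &&\text{(Proposition~\ref{prop:parity})}\\
&=\chi\big(\cB_\psi(t)\big) &&\text{(Proposition~\ref{prop:FPF})}.
\end{align*}
The middle one is the main difficulty. The variety $X(t)$ is made of components of a fixed locus in a Slodowy variety. The positive grading on the noncommutative resolution of that variety bounds from below the weights of $\CC^\times$ on the Hodge cohomology of $X(t)$. For an Arthur parameter, $\xi$ has weight exactly $2$ and proper critical locus, and Serre duality then turns the lower bound into an equality on the Koszul cohomology of $d\xi$. This forces $s_\psi$ to act on $H^n(t)$ by $(-1)^n$.

Our results have two limits. They say nothing about members of the packet without Iwahori-fixed vectors. Also, \eqref{eq:main} is an identity of multiplicities; we do not construct a Hecke algebra action on the homology of $\cB_\psi$.

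\subsection{Relation to other work}

For tempered $\psi$, \eqref{eq:main} and \eqref{eq:iff} follow from \cite{KL} and \cite{DLP}. For $\GL_n$ the packets are singletons \cite{CR}; Example~\ref{ex:GL} recovers this for unramified $\psi$. For classical groups, \eqref{eq:sign} can be deduced from the comparison with Arthur's packets in \cite{CHLLRX}, which goes through twisted endoscopy. Our proof is local and covers the exceptional and general spin groups as well. Ciubotaru and Okada \cite{CO} showed that the multiplicities $\langle 1,\pi\rangle$ are determined by a linear system built from intersection cohomology and the Fourier transform, and they computed tables for exceptional groups. We use neither input.

In type $A$, Euler characteristics of varieties of flags stable under two commuting operators define Lusztig's semicanonical basis \cite{Lusztig}. Its conjectural relation to characteristic cycles, studied with Milnor fibres by Deng and Xu \cite{DX}, suggested the shape of \eqref{eq:main}. The idea of a Springer theory for commuting nilpotent pairs goes back to Ginzburg \cite{Ginzburg}. The case $s=1$ of Proposition~\ref{prop:FPF} is an instance of A'Campo's theorem on Lefschetz numbers of monodromy \cite{ACampo}. The deep input in Section~\ref{sec:bound} is \cite{BM}. Resolutions of the diagonal bimodule of the same algebra have been used by Propp \cite{Propp} to bound coherent Springer sheaves.

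\subsection{Notation}

The residue field of $F$ has $q$ elements, and $\mathrm{Fr}\in W_F$ satisfies $|\mathrm{Fr}|=q$. We fix a split maximal torus $T$, a Borel subgroup containing it, and the corresponding Iwahori subgroup $I$ of $G(F)$. For $t\in\dT$, let $\nu_t$ be the unramified character of $T(F)$ with parameter $\mathrm{Fr}\mapsto t$. Because $G$ has connected centre, semisimple elements of $\dG$ have connected centralizers.

The letter $B$ always denotes a Borel subgroup of $\dG$, with Lie algebra $\fb$. Its reductive quotient is canonically $\dT$. We fix a nondegenerate invariant symmetric form $(\ ,\ )$ on $\Lie\dG$.

Varieties are complex and cohomology has complex coefficients. For a constructible function $\varphi$ on $Z$ we put $\int_Z\varphi\,d\chi=\sum_c c\,\chi(\varphi^{-1}(c))$. If $\kappa$ is a $\CC^\times$-action, a section or class $\omega$ has \emph{weight} $w$ when $\kappa(z)^*\omega=z^w\omega$.

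\section{Preliminaries on ABV-packets}

\subsection{Galois/geometric side}

Let $(e_1,h_1,f_1)$ and $(e_2,h_2,f_2)$ be the commuting $\mathfrak{sl}_2$-triples given by the two factors $\SL_2(\CC)$ of $\psi$. Set
\[
\tau=\psi(\mathrm{Fr},1,1),\qquad h=h_1+h_2,\qquad \sigma=\tau q^{h/2}.
\]
The infinitesimal parameter $\lambda$ of $\psi$ sends $\mathrm{Fr}$ to $\sigma$. Since $\tau$ lies in a compact subgroup, an algebraic subgroup of $\dG$ contains $\sigma$ if and only if it contains $\tau$ and its Lie algebra contains $h$.

Let $J=Z_{\dG}(\tau)$, and let $\fj_i$ be the $i$-eigenspace of $\ad h$ on $\fj=\Lie J$. The Vogan variety of $\lambda$ is $V=\fj_2$. The connected group $H=Z_{\dG}(\sigma)$, with Lie algebra $\fj_0$, acts on it with finitely many orbits. We identify $V^*$ with $\fj_{-2}$. The union of the conormal bundles of the orbits is
\[
\Lambda=\{(y,\eta)\in V\times V^*\mid [y,\eta]=0\}.
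\]
Let $C_\psi$ be the orbit of $e_1$, and put $d(\psi)=\dim C_\psi$. The next lemma is in \cite[Section 6]{CFMMX}; we include a short proof.

\begin{lemma}\label{lem:open}
The $H$-orbit of $(e_1,f_2)$ is open in $\Lambda$.
\end{lemma}

\begin{proof}
The Zariski tangent space of $\Lambda$, modulo that of the orbit, is the middle cohomology of
\[
\fj_0\to\fj_2\oplus\fj_{-2}\to\fj_0 .
\]
This is a graded piece of the Koszul complex of $(\ad e_1,\ad f_2)$ on $\fj$. On an irreducible summand $R_1\otimes R_2$ of $\fj$, the middle Koszul cohomology is
\[
(\operatorname{coker}e_1\otimes\ker f_2)\oplus(\ker e_1\otimes\operatorname{coker}f_2).
\]
To contribute, the first term would need $h$-eigenvalue $2$ and the second would need $-2$. Their eigenvalues are $\leq 0$ and $\geq0$, respectively. So the tangent spaces agree.
\end{proof}

Put
\[
N=V\cap\ker\ad f_1,\qquad S=e_1+N,\qquad \xi(y)=(f_2,y),\qquad \kappa(z)=z^{h_2}\in H.
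\]
Note that $\kappa(-1)=s_\psi$. The action $\kappa$ fixes $e_1$ and has eigenvalues $z^w$ with $w\geq2$ on $N$, so it contracts $S$ to $e_1$. The function $\xi$ has weight $2$. Since $V=[\fj_0,e_1]\oplus N$, contraction shows that $S$ is transverse to every orbit and that $S\cap C_\psi=\{e_1\}$. The group $Z_\psi=Z_{\dG}(\psi)$ preserves $S$ and $\xi$, and commutes with $\kappa$.

For an $H$-equivariant complex $\mathcal F$ on $V$, set
\[
\mu(\mathcal F)=R\Gamma\big(S,\,S\cap\xi^{-1}(1);\,\mathcal F\big).
\]
By contraction, this is the normal Morse complex of $\mathcal F$ at the covector $(e_1,f_2)$, which is nondegenerate by Lemma~\ref{lem:open}. If $\mathcal F$ is perverse, then $\mu(\mathcal F)$ is concentrated in degree $-d(\psi)$ \cite[Part II, Section 6.A]{GM}.

\subsection{Spectral side}

Let $\Pi^I_\lambda$ be the set of irreducible Iwahori-spherical representations of $G(F)$ with infinitesimal parameter $\lambda$. For $t\in\dT$, let $\cB(t)$ be the variety of Borel subgroups $B\ni\sigma$ for which the image of $\sigma$ in $\dT$ is $t$. It is smooth and projective, and it is empty unless $t$ is conjugate to $\sigma$. In this notation
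\[
\cB_\psi(t)=\{B\in\cB(t)\mid e_1,\,f_2,\,h_2\in\fb\}.
\]
Consider the vector bundle $\widetilde V(t)=\{(B,y)\mid B\in\cB(t),\ y\in V\cap\fb\}$ and its proper projection $p_t:\widetilde V(t)\to V$.

\begin{proposition}[Kazhdan--Lusztig, Ginzburg]\label{prop:KL}
The Deligne--Langlands correspondence attaches to each $\pi\in\Pi^I_\lambda$ a simple $H$-equivariant perverse sheaf $\cP(\pi)$ on $V$, with support of dimension $d(\pi)$, such that
\[
Rp_{t*}\CC\cong\bigoplus_{\pi,\,j}\cP(\pi)[-j]^{\oplus m_j(\pi,t)},
\qquad \sum_j m_j(\pi,t)=[r(\pi):\nu_t].
\]
Moreover, $m_j(\pi,t)=0$ unless $j\equiv d(\pi)\pmod 2$.
\end{proposition}

\begin{proof}
We use the usual normalization, in which spherical representations correspond to the zero orbit. By \cite[Theorems 8.6.7 and 8.6.12]{CG}, see also \cite{KL}, the Iwahori--Hecke algebra specialized at $\sigma$ is the Ext algebra of $\bigoplus_tRp_{t*}\CC$, and $\pi^I$ is the multiplicity space of $\cP(\pi)$. Bernstein's subalgebra $\CC[\dT]$ acts through equivariant line bundles, and the summand indexed by $t$ gives its generalized $t$-eigenspace. Under $\pi^I\cong r(\pi)$ \cite{Casselman}, this is the generalized $\nu_t$-eigenspace.

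The fibres of $p_t$ have no odd cohomology \cite{DLP}, and the generic stalk of $\cP(\pi)[-j]$ lies in degree $j-d(\pi)$. This gives the parity statement.
\end{proof}

\subsection{The packet and its pairing}

For $\pi\in\Pi^I_\lambda$, put $Q(\pi)=H^{-d(\psi)}\mu(\cP(\pi))$. This is a representation of $\pi_0(Z_\psi)$. Define
\[
\Pi^I_\psi=\{\pi\in\Pi^I_\lambda\mid Q(\pi)\neq0\},\qquad \langle s,\pi\rangle=\trace(s,Q(\pi)).
\]
This is the definition by normal Morse groups of \cite{ABV} and \cite{Vogan}. Its agreement with the vanishing cycles definition of \cite{CFMMX} is explained in \cite{CHLLRX}.

\section{A smooth model for the packet}\label{sec:model}

Let $X(t)=p_t^{-1}(S)$. Since $p_t$ is $H$-equivariant, it is transverse to $S$, so $X(t)$ is smooth. It is projective over $S$ and carries commuting actions of $\kappa$ and $Z_\psi$. We write $\xi$ also for the pullback of $\xi$ to $X(t)$, and put
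\[
H^n(t)=H^n\big(X(t),\xi^{-1}(1)\big).
\]

\begin{proposition}\label{prop:model}
As representations of $Z_\psi$,
\[
H^n(t)\cong\bigoplus_{\pi\in\Pi^I_\psi}Q(\pi)^{\oplus m_{n+d(\psi)}(\pi,t)}.
\]
\end{proposition}

\begin{proof}
The decomposition in Proposition~\ref{prop:KL} holds in the $H$-equivariant derived category, because $H$ is connected. Apply $\mu$ and proper base change.
\end{proof}

\begin{lemma}\label{lem:crit}
The critical locus of $\xi$ on $X(t)$ is $\{(B,e_1)\in X(t)\mid f_2\in\fb\}$. In particular it is proper, and its $\kappa$-fixed locus is $\cB_\psi(t)$.
\end{lemma}

\begin{proof}
The image of $dp_t$ at $(B,y)$ is $U=[\fj_0,y]+(V\cap\fb)$. The tangent space of $X(t)$ maps onto $U\cap N$. The annihilator of $V\cap\fb$ in $V^*$ is $V^*\cap\fb$. Therefore $(B,y)$ is critical if and only if some $\eta\in V^*$ satisfies
\[
\eta-f_2\in N^\perp,\qquad [y,\eta]=0,\qquad \eta\in\fb .
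\]
Consider the linear map $L_y:V^*\to N^*\oplus\fj_0$, $\eta\mapsto(\eta|_N,[y,\eta])$. The first two conditions say that $L_y(\eta-f_2)=(0,-[y,f_2])$. The map $L_{e_1}$ is injective. So for $y=e_1$ they force $\eta=f_2$, and $(B,e_1)$ is critical exactly when $f_2\in\fb$.

Now let $(B,y)$ be any critical point. The critical locus is $\kappa$-stable, so we may take $y$ as close to $e_1$ as we like. Near $e_1$ the maps $L_y$ have uniformly bounded left inverses, so $\eta$ is then close to $f_2$. By Lemma~\ref{lem:open}, $y\in C_\psi\cap S=\{e_1\}$.
\end{proof}

\section{A bound on weights}\label{sec:bound}

Let $Y$ be the Slodowy variety of $e_1$ in $\fj$. It consists of the pairs $(\fb',y)$, where $\fb'$ is a Borel subalgebra of $\fj$ and $y\in[\fb',\fb']$ lies in $e_1+\ker\ad f_1$. It is smooth and quasi-projective. It carries the action
\[
\gamma(z)(\fb',y)=\big(\Ad(z^{-h_1})\fb',\ z^2\Ad(z^{-h_1})y\big).
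\]
Choose a maximal torus $D$ of $Z_J(e_1,h_1,f_1)$ containing $\kappa(\CC^\times)$. It acts on $Y$ and commutes with $\gamma$. We need two published results.

\begin{theorem}[{\cite[Theorem 1.5.1, Sections 5.2, 5.3.2 and 6]{BM}}]\label{thm:BM}
There are vector bundles $\cE_1,\dots,\cE_k$ on $Y$, equivariant for the product of $\gamma$ with a finite cover of $D$, with the following properties.
\begin{enumerate}
\item The bundle $\bigoplus_i\cE_i$ generates the derived category of $Y$, and $\operatorname{Ext}^{>0}(\cE_i,\cE_j)=0$.
\item All $\gamma$-weights on $\Hom(\cE_i,\cE_j)$ are $\geq0$. The part of weight zero is $\CC\cdot\mathrm{id}$ if $i=j$, and is $0$ otherwise.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Section 4]{ACH}}]\label{thm:ACH}
Let $g$ be an automorphism of finite order of a smooth quasi-projective variety $Y$, and let $\Gamma_g:Y\to Y\times Y$ be its graph. The cohomology sheaf of $L\Gamma_g^*\cO_\Delta$ in degree $-a$ is canonically $\Omega^a_{Y^g}$, and
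$L\Gamma_g^*\cO_\Delta\cong\bigoplus_a\Omega^a_{Y^g}[a]$.
\end{theorem}

\begin{lemma}\label{lem:bound}
Let $g\in\gamma(\CC^\times)\cdot D$ have finite order. Every $\gamma$-weight on $H^b(Y^g,\Omega^a)$ is at least $a-b$.
\end{lemma}

\begin{proof}
Let $A^+_{ij}$ be the part of $\Hom(\cE_i,\cE_j)$ of weight $\geq1$. On $Y\times Y$, form the $\gamma$-equivariant bar complex whose term in degree $-n$ is
\[
\mathcal R_n=\bigoplus_{i_0,\dots,i_n}\big(\cE_{i_0}\boxtimes\cE_{i_n}^\vee\big)\otimes A^+_{i_0i_1}\otimes\cdots\otimes A^+_{i_{n-1}i_n}.
\]
Evaluation gives a map $\mathcal R_\bullet\to\cO_\Delta$. Apply $R\Hom(\bigoplus_{i,j}\cE_i\boxtimes\cE_j^\vee,-)$ to it. By Theorem~\ref{thm:BM}, the result is the normalized bar resolution of $\operatorname{End}(\bigoplus_i\cE_i)$ over its semisimple part of weight zero. The bundles $\cE_i\boxtimes\cE_j^\vee$ generate the derived category of $Y\times Y$ \cite[Lemma 3.4.1]{BvdB}. Hence $\mathcal R_\bullet$ is a flat resolution of $\cO_\Delta$.

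We have $g^*\cE_i\cong\cE_i$ as $\gamma$-equivariant bundles. So the sheaves $\Gamma_g^*\mathcal R_n$ have no higher cohomology, and $R\Gamma(Y,L\Gamma_g^*\cO_\Delta)$ is computed by a complex whose term in degree $-n$ is
\[
\bigoplus_{i_0,\dots,i_n}\Hom(\cE_{i_n},\cE_{i_0})\otimes A^+_{i_0i_1}\otimes\cdots\otimes A^+_{i_{n-1}i_n}.
\]
All weights here are $\geq n$. The same therefore holds for $\mathbb H^{-n}(Y,L\Gamma_g^*\cO_\Delta)$.

The hypercohomology spectral sequence of $L\Gamma_g^*\cO_\Delta$ is $\gamma$-equivariant, and it degenerates by Theorem~\ref{thm:ACH}. Thus $H^b(Y^g,\Omega^a)$ is an equivariant subquotient of $\mathbb H^{b-a}$.
\end{proof}

\begin{proposition}\label{prop:bound}
Let $X$ be $X(t)$ or its fixed locus $X(t)^{s_\psi}$. Every $\kappa$-weight on $H^b(X,\Omega^a)$ is at least $a-b$.
\end{proposition}

\begin{proof}
Put $\delta(z)=\gamma(z)\kappa(z)^{-1}$. Its fixed locus is
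\[
Y^\delta=\{(\fb',y)\mid h\in\fb',\ y\in S\cap\fb'\},
\]
and $\gamma=\kappa$ there. The map $B\mapsto\fb\cap\fj$ identifies each connected component of the variety of Borel subgroups containing $\tau$ with the flag variety of $J$. It therefore identifies each connected component of $X(t)$, $\kappa$-equivariantly, with a connected component of $Y^\delta$.

Let $\zeta$ be a root of unity of sufficiently large odd prime order. Then $Y^{\delta(\zeta)}=Y^\delta$ and $Y^{\delta(\zeta)s_\psi}=(Y^\delta)^{s_\psi}$. Apply Lemma~\ref{lem:bound} to these two elements.
\end{proof}

\section{Arthur's sign}\label{sec:sign}

\begin{proposition}\label{prop:parity}
Let $X$ be $X(t)$ or $X(t)^{s_\psi}$. Then $s_\psi$ acts on $H^n(X,\xi^{-1}(1))$ by the scalar $(-1)^n$.
\end{proposition}

\begin{proof}
We may replace $X$ by a connected component, of dimension $d$. Define the \emph{level} of an $a$-form of weight $w$ to be $w-2a$. Since $\xi$ has weight $2$, the differential of the Koszul complex $\mathcal K=(\Omega_X^\bullet,d\xi\wedge)$ preserves levels.

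We claim that $\mathbb H^n(X,\mathcal K)$ is concentrated in level $-n$. It is filtered by subquotients of the groups $H^b(X,\Omega^a)$ with $a+b=n$. By Proposition~\ref{prop:bound}, any level $m$ occurring in it satisfies
\begin{equation}\label{eq:level}
m\geq(a-b)-2a=-n.
\end{equation}
The cohomology sheaves of $\mathcal K$ are supported on the critical locus of $\xi|_X$. As $\xi$ is $s_\psi$-invariant, this is the intersection of $X$ with the locus in Lemma~\ref{lem:crit}, so it is proper. The wedge product and Serre duality therefore give a perfect invariant pairing
\[
\mathbb H^n(X,\mathcal K)\times\mathbb H^{2d-n}(X,\mathcal K)\to\CC .
\]
It pairs level $m$ with level $-2d-m$. Applying \eqref{eq:level} in degree $2d-n$ gives $-2d-m\geq n-2d$, that is, $m\leq-n$. This proves the claim.

We now use the comparison theorem for twisted de Rham cohomology \cite{Sabbah,HR}:
\begin{equation}\label{eq:dR}
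\mathbb H^n\big(X,(\Omega^\bullet_X,d+d\xi\wedge)\big)\cong H^n\big(X,\xi^{-1}(c)\big),\qquad c\ll0 .
\end{equation}
It is given by integration over rapid decay cycles, so it commutes with automorphisms of $(X,\xi)$. Using $\kappa$, we may replace $c$ by $1$, compatibly with $s_\psi$.

Cover $X$ by finitely many $\kappa$-stable affine open sets. Let $C=\bigoplus_mC_m$ be the total \v Cech complex computing the left side of \eqref{eq:dR}, graded by level. The element $s_\psi=\kappa(-1)$ acts on $C_m$ by $(-1)^m$. The differential is $\partial+d$, where $\partial$ is the sum of the \v Cech differential and $d\xi\wedge$. Here $\partial$ preserves the level and $d$ lowers it by $2$. So $F_m=\bigoplus_{i\geq0}C_{m-2i}$ is a subcomplex, and $F_m/F_{m-2}=(C_m,\partial)$. By the claim, this quotient has cohomology only in degree $-m$.

For $m<-3d$, the complex $F_m$ is acyclic. Indeed, filter it by the degree of forms. The graded pieces compute the parts of $H^\bullet(X,\Omega^a)$ in certain weights $\leq m+2a<-d$, and these vanish by Proposition~\ref{prop:bound}.

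By induction on $m$, we get $H^n(F_m)=0$ whenever $n\not\equiv m\pmod2$. The $(-1)^{n+1}$-eigenspace of $s_\psi$ in $C$ is the increasing union of these $F_m$. So it has no cohomology in degree $n$.
\end{proof}

\begin{theorem}\label{thm:sign}
For every $\pi\in\Pi^I_\psi$, the element $s_\psi$ acts on $Q(\pi)$ by the scalar $(-1)^{d(\pi)-d(\psi)}$. Consequently, for all $s\in Z_\psi$,
\[
\sum_{\pi\in\Pi^I_\psi}\langle s_\psi s,\pi\rangle\,[\pi]=\sum_{\pi\in\Pi^I_\psi}(-1)^{d(\pi)-d(\psi)}\langle s,\pi\rangle\,[\pi].
\]
\end{theorem}

\begin{proof}
Since $r(\pi)\neq0$, there are $t$ and $j$ with $m_j(\pi,t)>0$. By Proposition~\ref{prop:KL}, $j\equiv d(\pi)\pmod 2$. By Proposition~\ref{prop:model}, $Q(\pi)$ is a summand of $H^{j-d(\psi)}(t)$. Now apply Proposition~\ref{prop:parity}.
\end{proof}

\section{Fixed-point formula}

We first define the signs that enter the formula. Let
\[
E=\{A\in\fj\mid [h_1,A]=-A,\ [h_2,A]=A\},\qquad \beta(A,A')=\big([A,e_1],[A',f_2]\big).
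\]
The form $\beta$ is symmetric because $[e_1,f_2]=0$, and it is $Z_\psi$-invariant. For $B\in\cB_\psi$, put
\[
E_B=\{A\in E\mid [A,e_1]\in\fb\},\qquad \overline E_B=E_B/\operatorname{rad}(\beta|_{E_B}).
\]
If $s\in Z_\psi$ fixes $B$, then $s$ acts orthogonally on $\overline E_B$. We set
\[
\varepsilon(s,B)=\det(s,\overline E_B)\in\{\pm1\}.
\]

\begin{lemma}\label{lem:hessian}
Let $B\in\cB_\psi(t)$. Let $\mathcal T_1$ be the subspace of the tangent space of $X(t)$ at $(B,e_1)$ on which $\kappa(z)$ acts by $z$. Then $\mathcal T_1=E_B/(E\cap\fb)$, and the Hessian of $\xi$ on $\mathcal T_1$ is induced by $\beta$.
\end{lemma}

\begin{proof}
The tangent space consists of the pairs $(A,u)\in\fj_0/(\fj_0\cap\fb)\oplus N$ with $u-[A,e_1]\in\fb$. The eigenvalues of $h_2$ on $N$ are $\geq2$. So on $\mathcal T_1$ we have $u=0$ and $A\in E$, which is the first assertion.

Take a curve $(g_vB g_v^{-1},y_v)$ in $X(t)$ tangent to $A\in E_B$. Write $g_v=\exp A_v$ with $A_v=vA+O(v^2)$ in $\fj_0$, and $y_v=e_1+v^2u+O(v^3)$. Both $y_v$ and $\Ad(g_v)f_2$ are nilpotent elements of $\Ad(g_v)\fb$, so they are orthogonal. Since $(f_2,e_1)=0$ and $([A_v,f_2],e_1)=0$, we obtain
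\[
0=\big(\Ad(g_v)f_2,y_v\big)=v^2(f_2,u)-\tfrac12v^2\beta(A,A)+O(v^3).
\]
Hence $\xi(y_v)=\tfrac12v^2\beta(A,A)+O(v^3)$.
\end{proof}

\begin{proposition}\label{prop:FPF}
For $s\in Z_\psi$ of finite order,
\[
\sum_n(-1)^n\trace\big(s\,s_\psi,H^n(t)\big)=\int_{\cB_\psi(t)^s}\varepsilon(s,B)\,d\chi .
\]
\end{proposition}

\begin{proof}
Let $X'=X(t)^{ss_\psi}$. By the Lefschetz formula for an automorphism of finite order, the left side is $\chi(X')-\chi(X'\cap\xi^{-1}(1))$.

The variety $X'$ is smooth and proper over $S$, so $\lim_{z\to0}\kappa(z)x$ exists for every $x\in X'$. By Bia{\l}ynicki-Birula's theorem \cite{BB}, the points attracted to a component of $(X')^\kappa$ form a locally trivial bundle of affine spaces over it. The fibre $X'_x$ over $x$ is equivariantly isomorphic to the part of $T_xX'$ that $\kappa$ contracts. Since $\xi$ has weight $2$,
\begin{equation}\label{eq:fibre}
\xi|_{X'_x}=\ell_x+Q_x,
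\end{equation}
where $\ell_x$ is linear in the coordinates of weight $2$ and $Q_x$ is quadratic in those of weight $1$.

If $\ell_x\neq0$, then $X'_x\cap\xi^{-1}(1)$ is an affine space. If $\ell_x=0$, it is an affine quadric, of Euler characteristic $1-(-1)^{\operatorname{rank}Q_x}$. Hence
\[
\chi(X')-\chi\big(X'\cap\xi^{-1}(1)\big)=\int_{\{x\in (X')^\kappa\,\mid\,\ell_x=0\}}(-1)^{\operatorname{rank}Q_x}\,d\chi .
\]
The covector $d\xi_x$ on $X(t)$ is $ss_\psi$-invariant and has weight $2$, so it vanishes exactly when $\ell_x$ does. By Lemma~\ref{lem:crit}, the domain of integration is $\cB_\psi(t)^s$.

Let $x=(B,e_1)$ lie in this domain. Since $s_\psi$ acts on $\mathcal T_1$ by $-1$, the space $\mathcal T_1\cap T_xX'$ is the $(-1)$-eigenspace of $s$ in $\mathcal T_1$. This eigenspace is $\beta$-orthogonal to the other eigenspaces of $s$. By Lemma~\ref{lem:hessian}, $\operatorname{rank}Q_x$ is therefore the dimension of the $(-1)$-eigenspace of $s$ in $\overline E_B$. The eigenvalues of $s$ on $\overline E_B$ other than $\pm1$ come in inverse pairs, so $(-1)^{\operatorname{rank}Q_x}=\varepsilon(s,B)$.
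\end{proof}

\begin{proposition}\label{prop:positive}
If $\cB_\psi(t)$ is non-empty, then $\chi(\cB_\psi(t))>0$.
\end{proposition}

\begin{proof}
Take $s=1$ in the preceding proof, so that $X'=X(t)^{s_\psi}$, and put $X'_1=X'\cap\xi^{-1}(1)$. That proof shows that the Euler characteristic of $H^\bullet(X',X'_1)$ is $\chi(\cB_\psi(t))$. Since $s_\psi$ acts trivially on $X'$, Proposition~\ref{prop:parity} shows that this cohomology lies in even degrees. It remains to show that it is non-zero.

Suppose it is zero. Then $H^\bullet(X')\to H^\bullet(X'_1)$ is an isomorphism of mixed Hodge structures. Both varieties are smooth, and $X'_1$ has codimension one. Let $P(Z)\in\mathbb Z[u]$ be the virtual Poincar\'e polynomial, which is additive, multiplicative, and satisfies $P(\mathbb A^1)=u^2$. Poincar\'e duality on each component gives
\[
P(X')=u^2P(X'_1).
\]

On the other hand, $X'$ has no coordinates of weight $1$, so $Q_x=0$ in \eqref{eq:fibre}. Let $Z$ be a component of $(X')^\kappa$, with attracting fibres of dimension $n_Z$. Over $Z\smallsetminus\cB_\psi(t)$, the variety $X'_1$ is piecewise a product with $\mathbb A^{n_Z-1}$. Over $Z\cap\cB_\psi(t)$ it is empty. Hence
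\[
P(X')-u^2P(X'_1)=\sum_Zu^{2n_Z}P\big(Z\cap\cB_\psi(t)\big).
\]
The polynomial of a non-empty variety has positive leading coefficient, so this sum is not zero. This is a contradiction.
\end{proof}

\section{Main result}

\begin{theorem}\label{thm:main}
Let $G$ be a split reductive $p$-adic group with connected centre, let $\psi$ be an unramified Arthur parameter for $G$, and let $t\in\dT$.
\begin{enumerate}
\item For every $s\in Z_{\dG}(\psi)$ of finite order,
\[
\sum_{\pi\in\Pi^I_\psi}\langle s,\pi\rangle\,[r(\pi):\nu_t]=\int_{\cB_\psi(t)^s}\varepsilon(s,B)\,d\chi .
\]
For $s=1$, the right side is $\chi(\cB_\psi(t))$.
\item The character $\nu_t$ occurs in the Jacquet module of some member of $\Pi^I_\psi$ if and only if $\cB_\psi(t)$ is non-empty.
\end{enumerate}
\end{theorem}

\begin{proof}
By Propositions~\ref{prop:KL} and \ref{prop:model}, the left side of (1) is $\sum_n\trace(s,H^n(t))$. By Proposition~\ref{prop:parity}, this equals $\sum_n(-1)^n\trace(ss_\psi,H^n(t))$. Proposition~\ref{prop:FPF} now gives (1).

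Each $\langle1,\pi\rangle$ is a positive integer. So $\nu_t$ occurs if and only if $\chi(\cB_\psi(t))>0$, and (2) follows from Proposition~\ref{prop:positive}.
\end{proof}

\begin{remark}
Every component of $Z_\psi$ contains elements of finite order. Also, the semisimplified Jacquet modules of the members of $\Pi^I_\lambda$ are linearly independent, by \cite[Section 5]{EM} and the reduction to graded Hecke algebras. So Theorem~\ref{thm:main} characterizes both the set $\Pi^I_\psi$ and its pairing.

For the stable distribution one takes $s=s_\psi$, by Theorem~\ref{thm:sign}. The multiplicity of $\nu_t$ in its Jacquet module is then $\int_{\cB_\psi(t)}(-1)^{\dim\overline E_B}\,d\chi$.
\end{remark}

\section{Parahoric fixed vectors}

Let $P$ be a standard parabolic subgroup of $G$, with Levi subgroup $M$. Let $K_P\subset G(\cO_F)$ be the preimage of $P(\mathbb F_q)$. Let $\cB^P_\psi$ be the variety of parabolic subgroups $P'\subset\dG$, of type dual to $P$, such that $P'$ contains $\psi(W_F\times B_+\times B_-)$ and $e_1$ lies in the nilradical of $\Lie P'$.

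\begin{corollary}\label{cor:parahoric}
We have
\[
\sum_{\pi\in\Pi^I_\psi}\langle1,\pi\rangle\dim\pi^{K_P}=\chi(\cB^P_\psi).
\]
Some member of the packet has a non-zero $K_P$-fixed vector if and only if $\cB^P_\psi$ is non-empty.
\end{corollary}

\begin{proof}
The dimension of $\pi^{K_P}$ is the number of spherical constituents of the Jacquet module $r_P(\pi)$ \cite[Proposition 6.7]{MP}. The Weyl group of $M$ acts on the set of elements of $\dT$ conjugate to $\sigma$. Choose a set $\Sigma$ of orbit representatives $t$ such that $|\alpha(t)|\leq1$ for every positive root $\alpha$ of $\widehat M$.

For $t\in\Sigma$, apply Proposition~\ref{prop:KL} to $M$, and write $\cB_M(t)$ for the analogue of $\cB(t)$. The map $p_t$ has image $\{0\}$. So the only irreducible representation of $M(F)$ whose Jacquet module contains $\nu_t$ is the spherical one, and the multiplicity is $c_t=\chi(\cB_M(t))>0$. Hence
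\[
\dim\pi^{K_P}=\sum_{t\in\Sigma}c_t^{-1}[r(\pi):\nu_t].
\]

Now send $B\in\bigsqcup_{t\in\Sigma}\cB_\psi(t)$ to the parabolic $P'\supset B$ of the given type. By the choice of $\Sigma$, the image of $\fb$ in the Levi quotient of $\Lie P'$ meets the $q$-eigenspace of $\sigma$ trivially and contains the $q^{-1}$-eigenspace. The first fact gives $P'\in\cB_\psi^P$.

Conversely, let $P'\in\cB^P_\psi$. The image of $\sigma$ in its Levi quotient determines one $t\in\Sigma$. The groups $B\in\cB(t)$ contained in $P'$ form a copy of $\cB_M(t)$. For each of them $e_1\in\fb$, and $f_2\in\fb$ by the second fact. So the fibre over $P'$ is the $\kappa$-fixed locus of this copy, which has Euler characteristic $c_t$. Thus our map is onto $\cB^P_\psi$, and
\[
\chi(\cB^P_\psi)=\sum_{t\in\Sigma}c_t^{-1}\chi(\cB_\psi(t)).
\]
Both assertions now follow from Theorem~\ref{thm:main}.
\end{proof}

\section{Examples}

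\begin{example}[General linear groups]\label{ex:GL}
Let $G=\GL_n$ and $\psi=\bigoplus_i\omega_i\boxtimes\operatorname{Sym}^{a_i-1}\boxtimes\operatorname{Sym}^{b_i-1}$, with each $\omega_i$ an unramified unitary character. The weight vectors of the $i$-th summand are indexed by the boxes of an $a_i\times b_i$ rectangle.

The torus that scales the summands has finitely many fixed points on $\cB_\psi$. They correspond to the orderings of all the boxes that restrict to a standard tableau on each rectangle. These orderings also index the Jacquet module of the product $\pi_\psi$ of the corresponding Speh representations. This product is irreducible and lies in the packet, so it accounts for the whole of \eqref{eq:main}. Hence $\Pi^I_\psi=\{\pi_\psi\}$, which is the unramified case of the theorem of \cite{CR}.
\end{example}

\begin{example}[Saito--Kurokawa]
Let $G=\operatorname{SO}_5$. Let $\psi$ be trivial on $W_F$ and given by the embedding $\SL_2\times\SL_2\subset\operatorname{Sp}_4$. Then $\cB_\psi$ consists of the $8/4=2$ Weyl chambers on which the roots of $e_1$ and $f_2$ are positive. The space $E$ is a line, and $[E,e_1]\subset\fb$ for exactly one of the two chambers.

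By Theorem~\ref{thm:main}, $\Pi^I_\psi$ has two members, each with a one-dimensional space of Iwahori-fixed vectors, and $s_\psi$ pairs with them by opposite signs. This is the Saito--Kurokawa packet attached to a Steinberg representation.
\end{example}

\begin{example}[$G_2$]
Let $G=G_2$. Let $\psi$ be trivial on $W_F$, with image $\operatorname{SO}_4$, and with $e_1$ a long root vector. In the coordinates $(h_1,h_2)$, the roots are
\[
(\pm2,0),\quad(0,\pm2),\quad(\pm1,\pm1),\quad(\pm1,\pm3).
\]
The variety $\cB_\psi$ consists of the chambers containing some $uh_1-vh_2$ with $u,v>0$. There are three of them, separated by the walls $u=v$ and $u=3v$. The line $[E,e_1]$ is the root space of $(1,1)$, and it lies in $\fb$ for two of the three.

So $\sum_\pi\langle1,\pi\rangle\dim\pi^I=3$. The members on which $s_\psi$ acts trivially contribute $1$ to this sum, and the others contribute $2$. If the two factors $\SL_2(\CC)$ are exchanged, the contributions become $2$ and $1$.
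\end{example}

\end{document}
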